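\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assumc}{Assumption (C)}
\newtheorem*{assump}{Assumption (P)}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\scshape Moderately interacting diffusions: a fluctuation theorem for all algebraic scalings}
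\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a system of $N$ moderately interacting diffusions in $\R^d$, each particle responds to the empirical density smoothed at a scale $\ep=N^{-\beta/d}$, where $0<\beta<1$. The density fluctuations are expected to be Gaussian and to solve a linearised Dean--Kawasaki equation. Oelschl\"ager proved this in 1987 for a gradient interaction and $\beta<d/(2d+4)$. For diffusivities that depend on the density, the available results require logarithmic scalings.

We prove the fluctuation theorem for every $\beta<1$ and in every dimension, with a rate of convergence. It covers gradient interactions, nonlinear density-dependent drifts and diffusivities, and cross-diffusion systems of Shigesada--Kawasaki--Teramoto type, as long as the limit equation has a smooth solution satisfying a parabolicity condition. For Oelschl\"ager's model we also compute the leading correction to the mean. It shows that the fluctuations can be centred at the mean-field solution if and only if $\beta<1/2$.
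\end{abstract}

\section{Introduction}

Moderately interacting particle systems, introduced by Oelschl\"ager~\cite{Oel85}, are a standard microscopic model for nonlinear diffusion. We consider $S$ species with $N$ particles each, whose positions $q_{\alpha,i}\in\R^d$ solve
\begin{equation}\label{eq:sde}
\mathrm{d}q_{\alpha,i}=\Big(b_\alpha\big(q_{\alpha,i},\rho_\ep(q_{\alpha,i})\big)-\lambda_\alpha\nabla\rho_{\ep,\alpha}(q_{\alpha,i})\Big)\dd t+\sqrt{2a_\alpha\big(q_{\alpha,i},\rho_\ep(q_{\alpha,i})\big)}\dd B_{\alpha,i}.
\end{equation}
Here the $B_{\alpha,i}$ are independent Brownian motions, $\lambda_\alpha\in\R$, and $\rho_\ep=(\rho_{\ep,\alpha})_{\alpha\le S}$ is the smoothed empirical density,
\[
\rho_{\ep,\alpha}:=w_\ep*\mu_\alpha,\qquad \mu_\alpha:=\frac1N\sum_{i=1}^N\delta_{q_{\alpha,i}},\qquad w_\ep:=\ep^{-d}w(\cdot/\ep).
\]
The interaction is called moderate when $\ep=N^{-\beta/d}$ with $0<\beta<1$. Its range then vanishes, while the number $N\ep^d$ of particles within range diverges. Set
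\[
\cN_\ep(\mu)_\alpha:=\Delta\big(a_\alpha(\cdot,w_\ep*\mu)\mu_\alpha\big)-\nabla\cdot\big(b_\alpha(\cdot,w_\ep*\mu)\mu_\alpha\big)+\lambda_\alpha\nabla\cdot\big(\mu_\alpha\nabla w_\ep*\mu_\alpha\big),
\]
and let $\cN_0$ be the same expression without the convolutions. The macroscopic equation for~\eqref{eq:sde} is
\begin{equation}\label{eq:pde}
\partial_t\rho=\cN_0(\rho),\qquad \rho(0)=\rho_0.
\end{equation}
We refer to the case $S=1$, $a=1$, $b=0$ as \emph{Oelschl\"ager's model}. There,~\eqref{eq:pde} is the viscous porous medium equation. The fluctuating hydrodynamics of Dean and Kawasaki~\cite{Dean,Kaw} predicts that the fluctuations of $\mu$ have order $N^{-1/2}$ and are governed by
\begin{equation}\label{eq:ldk}
\partial_tY=\cA^0Y+\nabla\cdot\big(\sqrt{2a(\cdot,\rho)\rho}\;\xi\big),
\end{equation}
where $\cA^0$ is the linearisation of $\cN_0$ at $\rho$ and $\xi$ is a vector-valued space-time white noise.

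Three difficulties stand in the way of a proof. First, the Lipschitz constants of the coefficients in~\eqref{eq:sde} are negative powers of $\ep$, so that Gronwall arguments for trajectories lead to logarithmic scalings. Second, for $\beta>1/2$ the nonlinear terms omitted from~\eqref{eq:ldk} are larger than the fluctuations themselves. Third, the system is out of equilibrium, and in general it has no explicit invariant measure.

The closest earlier result is Oelschl\"ager's fluctuation theorem~\cite{Oel87}, which treats his model for $\beta<d/(2d+4)$, with a deterministic $N$-dependent centring. Jourdain and M\'el\'eard~\cite{JM} allow the diffusivity to depend on the density. They use a logarithmic scaling and identify a deterministic deviation from~\eqref{eq:pde}. Recently, Huber~\cite{Hub} obtained Gaussian fluctuations for the Shigesada--Kawasaki--Teramoto (SKT) particle system (see also~\cite{CDHJ}), for a logarithmic scaling and under a smallness hypothesis. Chen, Holzinger and J\"ungel~\cite{CHJ} prove a central limit theorem for smoothed attractive Riesz potentials, whose limit equation is nonlocal. Dean--Kawasaki approximations beyond Gaussian order are justified in~\cite{CFIR,DJP}, for an interaction range that is fixed or shrinks logarithmically. Laws of large numbers of porous medium type are now available in the full moderate regime~\cite{PME}. To our knowledge, however, the fluctuation theorem has remained open for Oelschl\"ager's model with $\beta\ge d/(2d+4)$, and for density-dependent diffusivities with any $\beta>0$. We prove it for all $\beta<1$.

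Our starting point is the regularisation idea of Cornalba, Shardlow and Zimmer~\cite{CSZ}. They give each particle a width $\ep$, tied to $N$ by a scaling $N\ep^\theta\ge1$. The smoothed quantities are then function-valued It\^o processes, with a small noise whose covariance is determined by the density. A small-noise argument keeps the solution of the resulting model uniformly close to a deterministic one, in a region where the nonlinear coefficient is smooth. In~\cite{CSZ} the particles are independent and the aim is well-posedness. Here we carry out such an analysis for the interacting system, for every $\theta>d$. It allows us to expand the drift and the noise covariance in powers of the smoothed fluctuation field, to any prescribed accuracy.

The additional step is to remove the nonlinear terms by a sequence of polynomial correctors. This is a form of the perturbed test function method~\cite{PSV}. It is related to the expansions in $1/N$ of~\cite{CST} and to the iteration in~\cite{CFIR}. The point is that, in suitable norms, each corrector gains a power of $N$ and loses only a logarithm. These are the $L^1$--$L^\infty$ kernel norms familiar from constructive field theory~\cite{Sal}.

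\subsection{The classical argument and its limitation}

Let $\bar\mu$ solve the mean-field equation $\partial_t\bar\mu=\cN_\ep(\bar\mu)$, $\bar\mu(0)=\rho_0$, and put
\[
\eta:=\mu-\bar\mu,\qquad g:=\frac{1}{N\ep^d}.
\]

\emph{Step 1.} It\^o's formula gives $\mathrm d\mu=\cN_\ep(\mu)\dd t+\mathrm dM$. For a test function $\phi$, the martingale $\int\la \mathrm dM,\phi\ra$ has quadratic variation
\begin{equation}\label{eq:qv}
\frac2N\iint a(x,\rho_\ep(x))\,|\nabla\phi(x)|^2\,\mu_t(\mathrm dx)\dd t ,
\end{equation}
where integrals in $x$ include a sum over the species.

\emph{Step 2.} Expanding $\cN_\ep$ about $\bar\mu$, with linear part $\cA$ and remainder $\cB$, one obtains
\begin{equation}\label{eq:eta}
\mathrm d\eta=\big(\cA\eta+\cB(\eta)\big)\dd t+\mathrm dM.
\end{equation}

\emph{Step 3.} One shows that $\sqrt N\,\cB(\eta)$ vanishes and applies a martingale central limit theorem.

Since $w_\ep*\eta$ has order $g^{1/2}$, the term $\cB(\eta)$ has order $g$. Step~3 thus requires $\beta<1/2$, and Theorem~\ref{thm:mean} confirms that this obstruction is real. We show instead that $\cB(\eta)$ can be replaced by a deterministic quantity, with an error $o(N^{-1/2})$.

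\subsection{Outline of the paper and main results}

Section~\ref{s:2} contains the notation, together with Assumption~(C) on the coefficients and Assumption~(P) on the solution of~\eqref{eq:pde} on a time interval $[0,T]$. All results below are stated under these two assumptions and the scaling
\begin{equation}\label{eq:scaling}
\ep=\ep(N)\to0,\qquad N\ep^\theta\ge1\quad\text{for some }\theta>d.
\end{equation}
This includes every $\beta\in(0,1)$, as well as logarithmic scalings. We write $\cS$ for the space of $\R^S$-valued Schwartz functions.

\emph{Small-noise analysis of the regularised density.} This is carried out in Section~\ref{s:3}. Let $\|\eta\|_*$ be the supremum norm of $\eta$ after smoothing at scale $\ep$, as defined in Subsection~\ref{ss:not}.

\begin{prop}[High-probability uniform bound]\label{p:apriori}
For all $\kappa>0$ and $p\ge1$ there is a constant $C$ such that
\[
\mathbb P\Big(\sup_{t\le T}\|\eta_t\|_*\ge N^\kappa g^{1/2}\Big)\le CN^{-p}.
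\]
\end{prop}

\emph{Derivation of the linearised Dean--Kawasaki equation.} Section~\ref{s:4} concerns the fluctuation field
\[
Y^N_t:=\sqrt N\,(\mu_t-\E\mu_t).
\]
Let $s\mapsto P_{s,t}\varphi$ be the solution of $\partial_s\phi+\cA^*\phi=0$ with $\phi_t=\varphi$. Define $P^0_{s,t}$ in the same way from $\cA^0$.

\begin{prop}[Removal of the nonlinear terms]\label{p:lin}
For all $\varphi\in\cS$, $\kappa>0$ and $p\ge2$ there is a constant $C$ such that, for $t\le T$,
\[
\Big\|\la Y^N_t,\varphi\ra-\sqrt N\la\eta_0,P_{0,t}\varphi\ra-\sqrt N\int_0^t\la\mathrm dM_s,P_{s,t}\varphi\ra\Big\|_{L^p(\Omega)}\le CN^\kappa g^{1/2}.
\]
\end{prop}

Let $Y_0$ be the centred Gaussian field, independent of $\xi$, for which $\la Y_0,\varphi\ra$ has variance $\sum_\alpha\operatorname{Var}_{\rho_{0,\alpha}}(\varphi_\alpha)$. The solution of~\eqref{eq:ldk} is the Gaussian process
\[
\la Y_t,\varphi\ra=\la Y_0,P^0_{0,t}\varphi\ra-\int_0^t\!\!\int\sqrt{2a(\cdot,\rho)\rho}\;\nabla P^0_{s,t}\varphi\cdot\xi(\mathrm ds,\mathrm dx).
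\]
The main result of the paper reads as follows.

\begin{theorem}[Fluctuation theorem]\label{thm:clt}
The processes $Y^N$ converge in law to $Y$ in $C([0,T];\cS')$. Moreover, for $t_1,\dots,t_L\in[0,T]$, $\varphi_1,\dots,\varphi_L\in\cS$ and $\kappa>0$,
\begin{equation}\label{eq:rate}
\Big|\E\, e^{i\sum_l\la Y^N_{t_l},\varphi_l\ra}-\E\, e^{i\sum_l\la Y_{t_l},\varphi_l\ra}\Big|\le C\Big(\ep^2+\frac{N^\kappa}{\sqrt{N\ep^d}}\Big).
\end{equation}
\end{theorem}

The last result compares $\E\mu$ with the mean-field solution. We write $\hat w(k):=\int e^{-ik\cdot x}w(x)\dd x$.

\begin{theorem}[Threshold for the mean-field centring]\label{thm:mean}
Let $\varphi\in\cS$.
\begin{enumerate}
\item For every $\kappa>0$ we have $\sup_{t\le T}|\la\E\mu_t-\bar\mu_t,\varphi\ra|\le CN^\kappa g$. In particular, $\sqrt N(\mu-\bar\mu)$ converges in law to $Y$ if~\eqref{eq:scaling} holds with $\theta>2d$.
\item Consider Oelschl\"ager's model with $\lambda\neq0$. Then $N\ep^d\la\E\mu_t-\bar\mu_t,\varphi\ra\to\la\rho^{(1)}_t,\varphi\ra$ for each $t\le T$, where
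\[
\partial_t\rho^{(1)}=\Delta\big((1+\lambda\rho)\rho^{(1)}\big)+\Delta\Pi(\rho),\qquad\rho^{(1)}_0=0,
\]
and
\begin{equation}\label{eq:Pi}
\Pi(u):=\frac12\int_{\R^d}\Big(\frac{\lambda u\hat w(k)}{1+\lambda u\hat w(k)}-\log\big(1+\lambda u\hat w(k)\big)\Big)\frac{\mathrm dk}{(2\pi)^d}.
\end{equation}
The function $\rho^{(1)}$ does not vanish identically. Hence the finite-dimensional laws of $\sqrt N(\mu-\bar\mu)$ converge to those of $Y$ if and only if $N\ep^{2d}\to\infty$.
\end{enumerate}
\end{theorem}

The function $\Pi$ is the pressure correction given by the random phase approximation for equilibrium fluids~\cite{HM}. Here it is obtained from the dynamics, out of equilibrium. The linear parabolic estimates used in the paper are proved in Appendix~\ref{ap}.

\section{Notation and assumptions}\label{s:2}

\subsection{Notation}\label{ss:not}

We identify $\R^S$-valued functions on $\R^d$ with real functions on $\X:=\R^d\times\{1,\dots,S\}$. Thus $\mu$ is a measure of mass $S$ on $\X$, and $a(x,u)$, $b(x,u)$, $\lambda$ are evaluated according to the label of $x\in\X$. Derivatives and convolutions act on each copy of $\R^d$, and differences $x-y$ ignore the labels. The second argument of $a$ and $b$ always collects all species. We write $V\eta:=w_\ep*\eta$.

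Constants $c,C>0$ may depend on the data, on the exponents and on the test functions in a statement. They never depend on $N$, $\ep$, or the time and space variables, and $N$ is taken sufficiently large. The space $C_b^\infty$ consists of the smooth functions that are bounded together with each of their derivatives. We set
\[
\la x\ra:=\sqrt{1+|x|^2},\qquad\gamma_r(x):=r^{-d}\la x/r\ra^{-d-1},\qquad\|\psi\|_k:=\sum_{j\le k}\ep^j\|\nabla^j\psi\|_{L^1}.
\]

Let $J_n$ be the convolution kernel of $(1-\ep^2\Delta)^{-n}$, a mixture of Gaussians. It is the $\ep$-rescaling of a fixed positive probability density, whose derivatives up to order $2n-d-1$ are continuous and decay exponentially. For $y\in\X$, the function $J_n(\cdot-y)$ is understood to live on the copy of $\R^d$ containing $y$. We fix $n_0:=2d+3$ and define
\[
\|\eta\|_*:=\|J_{n_0}*\eta\|_{L^\infty}.
\]
This smoothing is undone by a differential operator: $\la\eta,\psi\ra=\int(J_{n_0}*\eta)\,(1-\ep^2\Delta)^{n_0}\psi$. Therefore
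\begin{equation}\label{eq:pair}
|\la\eta,\psi\ra|\le C\|\eta\|_*\|\psi\|_{2n_0},\qquad\ep^j\|\nabla^jV\eta\|_{L^\infty}\le C_j\|\eta\|_*\quad(j\ge0).
\end{equation}

It suffices to prove our results for small $\kappa$. From now on, $0<\kappa\le(1-d/\theta)/8$ and
\[
\delta:=N^\kappa g^{1/2},\qquad\tau:=\inf\{t\in[0,T]:\|\eta_t\|_*\ge\delta\},\qquad\inf\emptyset:=\infty.
\]
By~\eqref{eq:scaling} we have $g\le N^{-8\kappa}$, and so
\begin{equation}\label{eq:delta}
N^{-1/2}\le\delta\le N^{-3\kappa},\qquad g\delta^{-2}=N^{-2\kappa},\qquad\delta^3\le N^{-\kappa}g,\qquad\ep\ge N^{-1}.
\end{equation}

\subsection{Assumptions on the dynamics}

\begin{assumc}
The kernel $w$ is an even probability density of Schwartz class. The functions $a_\alpha$ and $b_\alpha$ are smooth on $\R^d\times\R^S$. They and each of their derivatives are bounded by a polynomial in $|u|$, uniformly in $x$, and $\inf a_\alpha>0$ on $\R^d\times[0,\infty)^S$. The initial positions are independent of each other and of the Brownian motions, and $q_{\alpha,i}(0)$ has density $\rho_{0,\alpha}$.
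\end{assumc}

For fixed $\ep$, the coefficients of~\eqref{eq:sde} are then bounded and Lipschitz. So~\eqref{eq:sde} is well posed, as is the corresponding McKean--Vlasov equation, whose law is $\bar\mu$. Let $I$ be the closure of $\hat w(\R^d)$. It is an interval with $[0,1]\subset I\subset[-1,1]$.

\begin{assump}
Equation~\eqref{eq:pde} has a non-negative solution $\rho\in C_b^\infty([0,T]\times\X)$. There is $c>0$ such that, for all $(t,x)$ and all $z\in I$, the eigenvalues of the matrix
\begin{equation}\label{eq:D}
\mathsf D_{\alpha\alpha'}(t,x,z):=\big(a_\alpha(x,\rho)+z\lambda_\alpha\rho_\alpha\big)\mathbf 1_{\alpha=\alpha'}+z\,\rho_\alpha\,\partial_{u_{\alpha'}}a_\alpha(x,\rho)
\end{equation}
have real part at least $c$.
\end{assump}

The matrix $\mathsf D(t,x,\hat w(\ep k))$ is the diffusion matrix seen by a perturbation of wave number $k$. The eigenvalue condition thus excludes instabilities at the scale of the interaction. No lower bound on $\rho$ is required.

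\begin{rem}
(a) If $S=1$ and $\hat w\ge0$, the eigenvalue condition only says that~\eqref{eq:pde} is uniformly parabolic at $\rho$. For Oelschl\"ager's model with $\lambda\ge0$ and $\hat w\ge0$, Assumption~(P) holds for every $T$ and every probability density $\rho_0\in C_b^\infty$, by classical parabolic theory~\cite{LSU}.

(b) In the SKT system, $\lambda=0$ and $a_\alpha=d_\alpha+\sum_{\alpha'}c_{\alpha\alpha'}u_{\alpha'}$, with $d_\alpha>0$ and $c_{\alpha\alpha'}\ge0$. Conjugation by $\operatorname{diag}(\rho)$ turns $\mathsf D$ into $(a_\alpha\mathbf 1_{\alpha=\alpha'}+zc_{\alpha\alpha'}\rho_{\alpha'})$. By Gershgorin's theorem, the eigenvalues have real part at least $\min_\alpha d_\alpha$. This extends by continuity to points where some $\rho_\alpha$ vanishes. Our results therefore hold as long as the solution is smooth, without smallness or detailed balance.
\end{rem}

\section{Small-noise analysis of the regularised density}\label{s:3}

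Subsection~\ref{ss:31} collects estimates for the linear and nonlinear parts of $\cN_\ep$. We apply them to the mean-field equation in Subsection~\ref{ss:32}, and to the particles in Subsection~\ref{ss:33}.

\subsection{Expansion about a smooth profile}\label{ss:31}

A \emph{profile} is a family $m=m^\ep$ such that $\ep^{-2}(m-\rho)$ is bounded in $C_b^\infty([0,T]\times\X)$. In this subsection and the next, $\cA$, $\cB$ and $P$ refer to an arbitrary profile $m$ in place of $\bar\mu$. For $f\in\{a,b\}$, suppressing the argument $x$, set
\begin{align*}
L_f\eta&:=f(Vm)\,\eta+m\,\partial_uf(Vm)V\eta,\\
R_f(\eta)&:=\big[f(Vm+V\eta)-f(Vm)\big]\eta+\big[f(Vm+V\eta)-f(Vm)-\partial_uf(Vm)V\eta\big]m.
\end{align*}
Then $\cN_\ep(m+\eta)=\cN_\ep(m)+\cA\eta+\cB(\eta)$, with
\begin{align}
\cA\eta&=\Delta L_a\eta-\nabla\cdot L_b\eta+\lambda\nabla\cdot(m\nabla V\eta+\eta\nabla Vm),\label{eq:A}\\
\cB(\eta)&=\Delta R_a(\eta)-\nabla\cdot R_b(\eta)+\lambda\nabla\cdot(\eta\nabla V\eta).\label{eq:B}
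\end{align}
Since $\nabla w$ is odd, the last term of~\eqref{eq:B} acts on a test function $\phi$ as $\la\eta^{\otimes2},\cQ\phi\ra$. Here $\cQ\phi(x,y)=0$ if the labels of $x$ and $y$ differ, and otherwise
\begin{equation}\label{eq:Q}
\begin{aligned}
\cQ\phi(x,y)&:=-\frac\lambda2\nabla w_\ep(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big)\\
&\phantom{:}=-\frac\lambda2\sum_{i,j}\ep^{-d}w_{ij}\Big(\frac{x-y}\ep\Big)\int_0^1\partial_{ij}\phi\big(y+v(x-y)\big)\dd v,
\end{aligned}
\end{equation}
with $w_{ij}(x):=x_j\partial_iw(x)$. The following lemma is proved in Appendix~\ref{ap}.

\begin{lemma}[Linear estimates]\label{l:linear}
Let $m$ be a profile, and let $0\le s\le t\le T$.
\begin{enumerate}
\item The operators $P_{s,t}$ and $P^0_{s,t}$ are continuous on $\cS$, uniformly in $\ep,s,t$, and $P_{s,t}\varphi-P^0_{s,t}\varphi=O(\ep^2)$ in $\cS$. If $f\in C_b^\infty([0,T]\times\X)$, then $\partial_tv=\cA^0v+f$, $v(0)=0$, has a solution in the same space.
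\item Let $r:=(\ep^2+t-s)^{1/2}$. For $j\le2n-2d-1$ and $x,y\in\X$,
\begin{equation}\label{eq:kernel}
\big|\nabla^j_x\big(P_{s,t}J_n(\cdot-y)\big)(x)\big|\le C_n\,r^{-j}\gamma_r(x-y).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{lemma}[Nonlinear estimate]\label{l:nonlinear}
There is $c_0>0$ with the following property. If $\mu=m+\eta$ is a finite non-negative measure and $\|\eta\|_*\le\zeta\le1$, then
\begin{align}
\int|\psi|\dd(\mu+|\eta|)&\le C\|\psi\|_d,\label{eq:mass}\\
|\la\cB(\eta),\phi\ra|&\le C\zeta^{1+c_0}\big(\|\nabla\phi\|_{d+2}+\|\nabla^2\phi\|_{d+2}\big).\label{eq:Bbound}
\end{align}
\end{lemma}

\begin{proof}
We have $J_{n_0}*\mu\le C$, and $J_{n_0}\ge c\ep^{-d}$ on the ball of radius $\sqrt d\,\ep$. Hence $\mu$ and $|\eta|$ give mass at most $C\ep^d$ to each cube of side $\ep$. Applying the embedding $W^{d,1}\subset C^0$ on each cube yields~\eqref{eq:mass}.

By~\eqref{eq:pair}, the first bracket in $R_f(\eta)$ has $j$th derivatives of order $\zeta\ep^{-j}$, and the second bracket is $O(\zeta^2)$. We use~\eqref{eq:pair} again for the remaining factor $\eta$, and in both variables for the kernel~\eqref{eq:Q}. With $k:=4n_0$, this gives
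\begin{equation}\label{eq:B1}
|\la\cB(\eta),\phi\ra|\le C\zeta^2\big(\|\nabla\phi\|_k+\|\nabla^2\phi\|_k\big).
\end{equation}
Alternatively, we can use~\eqref{eq:mass} for the unsmoothed factors $\eta$ in~\eqref{eq:B}, together with $|\nabla V\eta|\le C\zeta/\ep$. This gives
\begin{equation}\label{eq:B2}
|\la\cB(\eta),\phi\ra|\le C\zeta\ep^{-2}\|\phi\|_{d+2}.
\end{equation}
For $\sigma\in(0,1]$, let $\phi_\sigma:=w_{\sigma\ep}*\phi$. Then $\|\nabla^j\phi_\sigma\|_k\le C\sigma^{-k}\|\nabla^j\phi\|_0$. As $w$ is even, we also have $\|\phi-\phi_\sigma\|_{d+2}\le C\sigma^2\ep^2\|\nabla^2\phi\|_{d+2}$. Apply~\eqref{eq:B1} to $\phi_\sigma$ and~\eqref{eq:B2} to $\phi-\phi_\sigma$. We obtain~\eqref{eq:Bbound} with $\zeta^2\sigma^{-k}+\zeta\sigma^2$ in place of $\zeta^{1+c_0}$. The choice $\sigma=\zeta^{1/(k+2)}$ gives $c_0=2/(k+2)$.
\end{proof}

We shall use the test functions $\phi^{t,y}_s:=P_{s,t}J_{n_0}(\cdot-y)$, which satisfy $\la\eta,\phi_t^{t,y}\ra=J_{n_0}*\eta(y)$. The bound~\eqref{eq:kernel} applies to their derivatives of order up to $d+4$. Under the hypotheses of Lemma~\ref{l:nonlinear}, it follows that
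\begin{equation}\label{eq:Btest}
|\la\cB(\eta),\phi^{t,y}_s\ra|\le\frac{C\zeta^{1+c_0}}{\ep^2+t-s}.
\end{equation}
The integral of the right-hand side over $s\in[0,t]$ is at most $C\zeta^{1+c_0}\log(1/\ep)$.

\subsection{Regularity of the mean-field solution}\label{ss:32}

\begin{lemma}\label{l:profile}
The mean-field solution $\bar\mu$ is a profile.
\end{lemma}

\begin{proof}
For $f\in C_b^\infty$, the function $Vf$ has an expansion in powers of $\ep^2$ with leading term $f$. Fix $K\ge1$, insert $m=\rho+\sum_{j=1}^K\ep^{2j}m_j$ into $\partial_tm=\cN_\ep(m)$, and match powers of $\ep^2$. This leads to $\partial_tm_j=\cA^0m_j+f_j$, $m_j(0)=0$, where $f_j$ is determined by $\rho,m_1,\dots,m_{j-1}$. By Lemma~\ref{l:linear}(i), these equations can be solved successively in $C_b^\infty$. The resulting profile satisfies $\|\partial_tm-\cN_\ep(m)\|_{L^\infty}\le C\ep^{2K+2}$.

The function $t\mapsto\|\bar\mu_t-m_t\|_*$ is continuous and vanishes at $t=0$. Suppose that it first reaches $\ep^{2K}$ at a time $t\le T$. Test the equation for $\bar\mu-m$ with $\phi^{t,y}$, use~\eqref{eq:Btest} and $\|\phi_s^{t,y}\|_{L^1}\le C$, and take the supremum over $y$. We find
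\[
\ep^{2K}\le C\ep^{2K(1+c_0)}\log(1/\ep)+C\ep^{2K+2},
\]
which is false for small $\ep$. By~\eqref{eq:pair}, therefore, $\|\nabla^jV(\bar\mu-m)\|_{L^\infty}\le C\ep^{2K-j}$ on $[0,T]$. Since $K$ is arbitrary, every spatial derivative of $V\bar\mu-\rho$ is $O(\ep^2)$.

We may now regard $\bar\mu_\alpha$ and $\rho_\alpha$ as solutions of two scalar, linear, uniformly parabolic Fokker--Planck equations with the same initial datum. The coefficients and all their spatial derivatives are bounded, and they differ by $O(\ep^2)$. By classical linear theory, every spatial derivative of $\bar\mu-\rho$ is $O(\ep^2)$. The same bound for time derivatives follows by differentiating $\partial_t\bar\mu=\cN_\ep(\bar\mu)$ and~\eqref{eq:pde}.
\end{proof}

In the rest of Sections~\ref{s:3} and~\ref{s:4} we take $m=\bar\mu$.

\subsection{Uniform bound for the particles: proof of Proposition~\ref{p:apriori}}\label{ss:33}

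\begin{proof}[Proof of Proposition~\ref{p:apriori}]
We have to bound $\mathbb P(\tau\le T)$. By~\eqref{eq:eta} and~\eqref{eq:Btest},
\begin{equation}\label{eq:mild}
\big|\la\eta_{t\wedge\tau},\phi^{t,y}_{t\wedge\tau}\ra\big|\le|Z(t,y)|+C\delta^{1+c_0}\log N,
\end{equation}
where
\[
Z(t,y):=\la\eta_0,\phi_0^{t,y}\ra+\int_0^{t\wedge\tau}\la\mathrm dM_s,\phi_s^{t,y}\ra.
\]
Let $h:=\ep^{d+2}/N$. We let $y$ range over $h\mathbb Z^d\times\{1,\dots,S\}$, and $t$ over $T$ and the multiples of $h$ in $[0,T]$.

\emph{Step 1: Moments of $Z$.} Let $Q(y)$ be the quadratic variation of the stochastic integral in $Z(t,y)$. The coefficient $a(x,\rho_\ep)$ is bounded before $\tau$. So~\eqref{eq:qv} and~\eqref{eq:kernel} give
\[
Q(y)\le\frac CN\int_0^{t\wedge\tau}r^{-2}\int\gamma_r(x-y)^2\mu_s(\mathrm dx)\dd s,\qquad r^2=\ep^2+t-s.
\]
By~\eqref{eq:mass}, the inner integral is at most $Cr^{-d}$. Its sum over $y$ is at most $Ch^{-d}r^{-d}$, because $\mu_s$ has mass $S$ and $h\le r$. Since $\int_0^tr^{-d-2}\dd s\le C\ep^{-d}$, we get
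\[
Q(y)\le Cg,\qquad\sum_yQ(y)\le Ch^{-d}g.
\]
The variance $v(y)$ of $\la\eta_0,\phi_0^{t,y}\ra$ is at most $N^{-1}\int(\phi_0^{t,y})^2\rho_0$, and so it obeys the same two bounds. That term is a sum of independent centred variables, each bounded by $Cg$. For $p\ge2$, the inequalities of Burkholder--Davis--Gundy and Rosenthal yield
\[
\sum_y\E|Z(t,y)|^p\le Cg^{p/2-1}\sum_y\big(\E Q(y)+v(y)\big)\le Ch^{-d}g^{p/2}.
\]
Hence, outside an event of probability at most $Ch^{-d-1}N^{-\kappa p}$, we have $|Z(t,y)|\le\delta/2$ at all grid points. As $p$ is arbitrary, this probability decays faster than any power of $N$.

\emph{Step 2: Conclusion.} Suppose that we are outside this event and that $\tau\le T$. Let $t$ be the first grid time with $t\ge\tau$. By~\eqref{eq:kernel} and the backward equation, $\phi_\tau^{t,y}-\phi_t^{t,y}$ is $O(h\ep^{-d-2})$ in $L^\infty$. Moreover, $J_{n_0}*\eta_\tau$ has Lipschitz constant at most $C\ep^{-d-1}$. Thus~\eqref{eq:mild} and~\eqref{eq:delta} imply
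\[
\|\eta_\tau\|_*\le\delta/2+C\delta^{1+c_0}\log N+C/N<\delta.
\]
This contradicts the definition of $\tau$, since $t\mapsto\|\eta_t\|_*$ is continuous.
\end{proof}

\section{Derivation of the linearised Dean--Kawasaki equation}\label{s:4}

We introduce a class of polynomial functionals of $\eta$ in Subsection~\ref{ss:41}, and construct the correctors in Subsection~\ref{ss:42}. The two theorems are proved in Subsections~\ref{ss:43} and~\ref{ss:44}.

\subsection{Kernels and polynomial functionals}\label{ss:41}

A \emph{kernel} is a deterministic Schwartz function $\Phi$ on $\X^k$, which may depend on $N$ and, continuously, on time. We set
\[
[\Phi]:=\int|\Phi|\dd x_1\cdots\mathrm dx_k+\max_{i\le k}\,\sup_{x_i}\int|\Phi|\prod_{j\ne i}\mathrm dx_j .
\]
For $k=0$, a kernel is a number and $[\Phi]:=|\Phi|$. Given a sequence $\Lambda=\Lambda(N)$, we write
\[
\Phi\prec\Lambda\qquad\text{if}\qquad\ep^{|\nu|}[\partial^\nu\Phi]\le C_\nu\Lambda\ \text{ for every multi-index }\nu,
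\]
uniformly in $N$ and in time. Arguing as for~\eqref{eq:pair} in each variable, we see that $\Phi\prec\Lambda$ implies
\begin{equation}\label{eq:pairk}
|\la\eta^{\otimes k},\Phi\ra|\le C\Lambda\|\eta\|_*^k,\qquad\sup_x|\la\eta^{\otimes(k-1)},\Phi(x,\cdot)\ra|\le C\Lambda\|\eta\|_*^{k-1}.
\end{equation}
A subscript on an operator indicates the variable on which it acts.

\begin{lemma}[Operations on kernels]\label{l:ops}
The following properties hold.
\begin{enumerate}
\item The relation $\Phi\prec\Lambda$ is preserved if we permute the variables, integrate one of them out, or multiply by a function $f(x_i)$ that is uniformly bounded in $C_b^\infty$. It is also preserved if we add a variable $x_{k+1}$ by multiplying by $w_\ep(x_1-x_{k+1})$.
\item If $\nabla_1^2\Phi\prec\Lambda$, then $\cQ_1\Phi\prec\Lambda$.
\item If $\Phi\prec\Lambda$ and $k\ge2$, then $\Phi(x,x,x_3,\dots,x_k)\prec\ep^{-d}\Lambda$.
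\item If $\Phi\prec\Lambda$ and $\Psi_s:=\int_s^tP_{s,s'}^{\otimes k}\Phi_{s'}\dd s'$, then $\nabla^j\Psi\prec\Lambda\log N$ for $j=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i)--(iii), the scaled derivatives of the new kernel are sums of expressions of the same form, with $w$ possibly replaced by another Schwartz function. So it suffices to bound $[\,\cdot\,]$.

(i) Only the last operation needs comment. If $x_{k+1}$ is an integration variable, we integrate it first and use $\|w_\ep\|_{L^1}\le C$. If it is the fixed variable, we first integrate over $x_2,\dots,x_k$, which gives at most $[\Phi]$ for each $x_1$, and then over $x_1$.

(ii) Fix $v$ in the second line of~\eqref{eq:Q}. If $x$ or $y$ is the fixed variable, we argue as in~(i). Otherwise we use the change of variables $(x,y)\mapsto(x-y,\,y+v(x-y))$, which preserves Lebesgue measure.

(iii) Use $\sup_{x_2}|\Phi|\le\int|\nabla_2^d\Phi|\dd x_2$.

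(iv) Given $\nu$, choose $n$ with $|\nu|\le2n-2d-1$. Write $\Phi=J_n^{\otimes k}*\tilde\Phi$, where $\tilde\Phi:=\prod_i(1-\ep^2\Delta_i)^n\Phi$ satisfies $[\tilde\Phi]\le C\Lambda$. With $r^2=\ep^2+s'-s$, the bound~\eqref{eq:kernel} gives
\begin{equation}\label{eq:tensor}
\big|\partial^\nu P_{s,s'}^{\otimes k}\Phi(x)\big|\le Cr^{-|\nu|}\int_{\X^k}\prod_{i}\gamma_r(x_i-y_i)\,|\tilde\Phi(y)|\dd y.
\end{equation}
Since $\|\gamma_r\|_{L^1}$ does not depend on $r$, it follows that $[\partial^\nu P_{s,s'}^{\otimes k}\Phi]\le Cr^{-|\nu|}\Lambda$. As $r\ge\ep$, this shows $\nabla^jP_{s,s'}^{\otimes k}\Phi\prec r^{-j}\Lambda$. Finally, $\int_s^tr^{-j}\dd s'\le C\log N$ for $j\le2$.
\end{proof}

A \emph{polynomial} is a functional $F_s(\eta)=\sum_{k=0}^{k_0}\la\eta^{\otimes k},\Phi_{k,s}\ra$ with symmetric kernels, where $k_0$ does not depend on $N$. We say that $F$ has \emph{size} $\Lambda$ if $\Phi_k\prec\Lambda\delta^{-k}$ for all $k$. It is \emph{regular of size} $\Lambda$ if the same holds also for $\nabla\Phi_k$ and $\nabla^2\Phi_k$. Its derivatives are
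\begin{align*}
DF(x)&:=\sum_kk\,\la\eta^{\otimes(k-1)},\Phi_k(x,\cdot)\ra,\\
D^2F(x,y)&:=\sum_kk(k-1)\la\eta^{\otimes(k-2)},\Phi_k(x,y,\cdot)\ra.
\end{align*}
If $F$ has size $\Lambda$ and $\|\eta\|_*\le\delta$, then $|F|\le C\Lambda$ by~\eqref{eq:pairk}. If $F$ is regular, we also have
\begin{equation}\label{eq:DF}
\|DF\|_{L^\infty}+\|\nabla DF\|_{L^\infty}\le C\Lambda/\delta.
\end{equation}

The quantity $F_s(\eta_s)$ is a smooth function of the particle positions. When the kernels are $C^1$ in time, It\^o's formula reads
\begin{equation}\label{eq:ito}
\mathrm dF_s(\eta_s)=(\cT F+\cR F)_s(\eta_s)\dd s+\la\mathrm dM_s,DF_s(\eta_s)\ra.
\end{equation}
Here $\cT$ acts on each kernel as $\partial_s+\sum_i\cA_i^*$, and
\begin{equation}\label{eq:R}
\cR F:=\la\cB(\eta),DF\ra+\frac1N\int a(x,V\mu)\,(\nabla_1\cdot\nabla_2D^2F)(x,x)\,\mu(\mathrm dx),\qquad\mu=\bar\mu+\eta.
\end{equation}
The kernel $\Psi$ of Lemma~\ref{l:ops}(iv) satisfies $\cT\Psi=-\Phi$ and $\Psi_t=0$. Inverting $\cT$ therefore costs a factor $\log N$. We show next that $\cR$ gains a power of $N$.

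\subsection{Construction of correctors: proof of Proposition~\ref{p:lin}}\label{ss:42}

\begin{lemma}\label{l:step}
Let $F$ be regular of size $\Lambda\le1$. There is a polynomial $G$ of size $N^{-2\kappa}\Lambda$ such that $|\cR F-G|\le C/N$ for all particle configurations with $\|\eta\|_*\le\delta$. If $F$ is linear in $\eta$, then $G$ has size $\delta\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $F=\la\eta^{\otimes k},\Phi\ra$ with $k\ge1$. The last term of~\eqref{eq:B} contributes $k\la\eta^{\otimes(k+1)},\cQ_1\Phi\ra$ to $\cR F$. This has size $\delta\Lambda$ by Lemma~\ref{l:ops}(ii).

The other contributions come from expressions of the form
\[
\mathcal I:=\int f(x,V\mu)\,\la\eta^{\otimes(l-1)},\Theta(x,\cdot)\ra\,\mu(\mathrm dx),
\]
where $f$ is $a$ or a component of $b$, and $\Theta\prec\Lambda'$ is a kernel in $l$ variables. Fix an integer $K$ with $3\kappa(K-2)\ge1$, so that $\delta^{K-2}\le1/N$. Expand $f(x,V\bar\mu+V\eta)$ in $V\eta$ up to order $K-1$. The remainder is $O(\delta^K)$ by~\eqref{eq:pair}. In the polynomial part, split $\mu=\bar\mu+\eta$. Each factor $V\eta(x)$ adds a variable to the kernel, the measure $\bar\mu(\mathrm dx)$ integrates $x$ out, and $\eta(\mathrm dx)$ retains it. Lemmas~\ref{l:profile} and~\ref{l:ops}(i), together with~\eqref{eq:pairk} and $\mu(\X)=S$, give
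\begin{equation}\label{eq:taylor}
\mathcal I=\sum_{j=0}^K\la\eta^{\otimes(l-1+j)},\Theta_j\ra+O(\Lambda'\delta^{l-1+K}),\qquad\Theta_j\prec\Lambda'.
\end{equation}

\emph{The terms $R_a$ and $R_b$.} Here $l=k$, the kernel $\Theta$ is $k\Delta_1\Phi$ or a component of $k\nabla_1\Phi$, and $\Lambda'=\Lambda\delta^{-k}$. Since $R_f(\eta)=f(V\mu)\mu-f(V\bar\mu)\bar\mu-L_f\eta$, exactly the terms $j=0,1$ are removed from~\eqref{eq:taylor}. Each remaining term has size $\delta^{j-1}\Lambda\le\delta\Lambda$. The error is $O(\delta^{K-1})$.

\emph{The second-order term in~\eqref{eq:R}.} This occurs only for $k\ge2$. Here $l=k-1$ and $\Theta(x,\cdot)=N^{-1}k(k-1)(\nabla_1\cdot\nabla_2\Phi)(x,x,\cdot)$. By Lemma~\ref{l:ops}(iii), we can take $\Lambda'=g\Lambda\delta^{-k}$. The $j$th term of~\eqref{eq:taylor} has size $g\delta^{j-2}\Lambda\le N^{-2\kappa}\Lambda$. The error is $O(\delta^{K-2})$.

We let $G$ be the sum of all these polynomial terms, with symmetrised kernels, and recall that $\delta\le N^{-2\kappa}$.
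\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
\emph{Step 1: The correctors.} Fix $t\le T$, and let $\phi_s:=P_{s,t}\varphi$ and $F^0_s(\eta):=\la\eta,\phi_s\ra$. By Lemma~\ref{l:linear}(i), $F^0$ is regular of size $\delta$. It satisfies $\cT F^0=0$. Given $F^{j-1}$, let $G^j$ be the polynomial provided by Lemma~\ref{l:step}, and define $F^j$ by
\[
\cT F^j=-G^j,\qquad F^j_t=0,
\]
using Lemma~\ref{l:ops}(iv). Then $G^1$ has size $\delta^2$. By induction, $G^j$ has size $\delta^2N^{-(j-1)\kappa}$, and $F^j$ is regular of size $\delta^2N^{-(j-1)\kappa}\log N$.

Fix an integer $j_0\ge1/\kappa$ and set $H:=\sum_{j=1}^{j_0}F^j$. This polynomial is regular of size $\delta^2\log N$, and $H_t=0$. When $\|\eta\|_*\le\delta$, the drift telescopes:
\[
(\cT+\cR)(F^0+H)=G^{j_0+1}+O(1/N)=O(1/N).
\]
Thus~\eqref{eq:ito} yields
\begin{equation}\label{eq:decomp}
\la\eta_t,\varphi\ra=\la\eta_0,\phi_0\ra+\int_0^t\la\mathrm dM_s,\phi_s\ra+H_0(\eta_0)+\int_0^t\la\mathrm dM_s,DH_s(\eta_s)\ra+\mathcal E,
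\end{equation}
where $|\mathcal E|\le C/N$ on $\{\tau>T\}$.

For every configuration we have $\|\eta\|_*+\|V\mu\|_{L^\infty}\le C\ep^{-d}$. By Assumption~(C) and~\eqref{eq:pairk}, all the polynomials, drifts and quadratic variations above are therefore bounded by a fixed power of $N$. By Proposition~\ref{p:apriori}, the event $\{\tau\le T\}$ contributes less than any power of $N$ to their moments. In particular, $\|\mathcal E\|_{L^p}\le C/N$.

\emph{Step 2: The correctors are almost deterministic.} By~\eqref{eq:DF}, both $DH$ and $\nabla DH$ are bounded by $C\delta\log N$ when $\|\eta\|_*\le\delta$. From~\eqref{eq:qv} and the Burkholder--Davis--Gundy inequality,
\[
\Big\|\int_0^t\la\mathrm dM_s,DH_s(\eta_s)\ra\Big\|_{L^p}\le CN^{-1/2}\delta\log N.
\]
Next, let $\eta_0'$ be obtained from $\eta_0$ by resampling one initial position. If $\|\eta_0\|_*$ and $\|\eta_0'\|_*$ are both at most $\delta$, the same holds on the segment between them. In that case $|H_0(\eta_0)-H_0(\eta_0')|\le CN^{-1}\delta\log N$. By Proposition~\ref{p:apriori}, this bound holds in $L^p$ as well. Now reveal the $SN$ initial positions one at a time. By Jensen's inequality, each martingale difference of $H_0(\eta_0)$ obeys the same $L^p$ bound. Burkholder's inequality then gives
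\[
\|H_0(\eta_0)-\E H_0(\eta_0)\|_{L^p}\le CN^{-1/2}\delta\log N.
\]
We subtract from~\eqref{eq:decomp} its expectation and multiply by $\sqrt N$. This proves the proposition with the bound $C\delta\log N$. The logarithm can be absorbed because $\kappa$ is arbitrary.
\end{proof}

\subsection{Noise replacement and tightness: proof of Theorem~\ref{thm:clt}}\label{ss:43}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
\emph{Step 1: Finite-dimensional laws.} Let $\psi_s:=\sum_l\mathbf 1_{s\le t_l}P_{s,t_l}\varphi_l$, and define $\psi^0$ in the same way from $P^0$. Set
\[
U:=\sqrt N\la\eta_0,\psi_0\ra,\qquad Z:=\sqrt N\int_0^{T\wedge\tau}\la\mathrm dM_s,\psi_s\ra.
\]
By Propositions~\ref{p:apriori} and~\ref{p:lin}, the first expectation in~\eqref{eq:rate} equals $\E e^{i(U+Z)}+O(\delta)$. The quadratic variation of $Z$ is
\[
Q=2\int_0^{T\wedge\tau}\!\!\int a(x,V\mu_s)|\nabla\psi_s|^2\,\mu_s(\mathrm dx)\dd s,
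\]
which is bounded by a constant. On $\{\tau>T\}$ we have $V\mu=\rho+O(\delta+\ep^2)$ uniformly. Using also~\eqref{eq:pair} and Lemmas~\ref{l:linear}(i) and~\ref{l:profile}, we find on this event
\[
Q=v+O(\delta+\ep^2),\qquad v:=2\int_0^T\!\!\int a(x,\rho)\rho\,|\nabla\psi^0_s|^2\dd x\dd s.
\]
The number $v$ is the variance produced by the noise in~\eqref{eq:ldk}. Conditionally on the initial positions, $e^{iZ+Q/2}$ has expectation one. Hence
\[
\E e^{i(U+Z)}=e^{-v/2}\,\E e^{iU}+O(\delta+\ep^2).
\]
Finally, $U$ is a normalised sum of bounded independent centred variables. So
\[
\E e^{iU}=\exp\Big(-\frac12\sum_\alpha\operatorname{Var}_{\rho_{0,\alpha}}(\psi^0_{0,\alpha})\Big)+O(N^{-1/2}+\ep^2).
\]
This proves~\eqref{eq:rate}, and with it the convergence of the finite-dimensional laws.

\emph{Step 2: Tightness.} Let $\varphi\in\cS$ and $s\le t\le t'$. By Lemma~\ref{l:linear}(i),
\[
P_{s,t'}\varphi-P_{s,t}\varphi=P_{s,t}(P_{t,t'}\varphi-\varphi)=O(t'-t)\quad\text{in }\cS.
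\]
All moments of $\sup_{s,x}a(x,V\mu_s)$ are bounded, by Proposition~\ref{p:apriori}. The two linear terms in Proposition~\ref{p:lin} therefore have increments of order $|t'-t|^{1/2}$ in $L^p$, and
\[
\|\la Y^N_{t'}-Y^N_t,\varphi\ra\|_{L^p}\le C\big(|t'-t|^{1/2}+N^{-\kappa}\big).
\]
Directly from~\eqref{eq:sde}, the left-hand side is also at most $CN^{C_0}|t'-t|^{1/2}$, with $C_0$ independent of $p$. The two estimates together give the bound $C|t'-t|^{\kappa/(2\kappa+2C_0)}$ for every $p$. Taking $p$ large, Kolmogorov's criterion shows that $\la Y^N,\varphi\ra$ is tight in $C([0,T])$. By Mitoma's theorem~\cite{Mit}, tightness of all these real processes and convergence of the finite-dimensional laws imply convergence in $C([0,T];\cS')$.
\end{proof}

\subsection{Correction to the mean: proof of Theorem~\ref{thm:mean}}\label{ss:44}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Taking expectations in~\eqref{eq:decomp} gives $\E\la\eta_t,\varphi\ra=\E H_0(\eta_0)+O(1/N)=O(\delta^2\log N)$. This proves~(i). We turn to~(ii).

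\emph{Step 1: Reduction to the first corrector.} In Oelschl\"ager's model $R_a=R_b=0$. Thus $\cR F^0=\la\eta^{\otimes2},\cQ\phi_s\ra$ exactly, and
\[
F^1_s=\la\eta^{\otimes2},\Psi_s\ra,\qquad\Psi_s=\int_s^tP_{s,s'}^{\otimes2}\cQ\phi_{s'}\dd s',\qquad\nabla^2\Psi\prec\log N.
\]
Let $\|\eta\|_*\le\delta$. By Lemma~\ref{l:ops}(ii), the first term of $\cR F^1$ is $O(\delta^3\log N)$. By Lemma~\ref{l:ops}(iii), replacing $\mu$ by $\bar\mu$ in its second term costs $O(g\delta\log N)$. Both errors are $o(g)$ by~\eqref{eq:delta}. Applying~\eqref{eq:ito} to $F^0+F^1$, we obtain
\begin{equation}\label{eq:mean}
\E\la\eta_t,\varphi\ra=\E\la\eta_0^{\otimes2},\Psi_0\ra+\frac2N\int_0^t\!\!\int\bar\mu_s(x)\,(\nabla_1\cdot\nabla_2\Psi_s)(x,x)\dd x\dd s+o(g).
\end{equation}
By~\eqref{eq:Q}, the kernel $\cQ\phi_{s'}$ and its scaled derivatives are bounded by $C\la x\ra^{-d-1}\gamma_\ep(x-y)$. Hence~\eqref{eq:tensor} gives, for every $j$,
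\begin{equation}\label{eq:dom}
\big|\nabla^jP_{s,s'}^{\otimes2}\cQ\phi_{s'}(x,y)\big|\le C_j(\ep^2+s'-s)^{-(d+j)/2}\la x\ra^{-d-1}.
\end{equation}
By independence of the initial positions, the first term on the right of~\eqref{eq:mean} is bounded by
\[
\frac2N\|\Psi_0\|_{L^\infty}\le\frac CN\int_0^T(\ep^2+s)^{-d/2}\dd s=o(g).
\]

\emph{Step 2: Rescaling.} Fix $s<t$, $x\in\R^d$ and $u>0$, and put $s':=s+\ep^2u$. For $v\in[0,u]$, define
\[
W_\ep(v,y,y'):=\ep^d\big(P^{\otimes2}_{s'-\ep^2v,\,s'}\cQ\phi_{s'}\big)(x+\ep y,x+\ep y').
\]
The second term on the right of~\eqref{eq:mean} equals
\begin{equation}\label{eq:rescaled}
2g\int_0^t\!\!\int\!\!\int_0^{(t-s)/\ep^2}\bar\mu_s(x)\,\nabla_y\cdot\nabla_{y'}W_\ep(u,0,0)\dd u\dd x\dd s.
\end{equation}
By~\eqref{eq:dom}, the integrand is dominated by $C(1+u)^{-1-d/2}\la x\ra^{-d-1}$, and all spatial derivatives of $W_\ep$ are bounded uniformly in $\ep$.

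In this model $\cA^*\phi=\Delta\phi+\lambda V\nabla\cdot(\bar\mu\nabla\phi)-\lambda\nabla V\bar\mu\cdot\nabla\phi$. So $\partial_vW_\ep$ and its spatial derivatives are bounded too. By the Arzel\`a--Ascoli theorem, $W_\ep$ converges along subsequences, locally uniformly with all spatial derivatives. Write $\bar\rho:=\rho(s,x)$ and $\phi^0:=P^0_{s,t}\varphi$. Each limit is a bounded solution of
\begin{align*}
\partial_vW&=(1+\lambda\bar\rho\,w*_y)\Delta_yW+(1+\lambda\bar\rho\,w*_{y'})\Delta_{y'}W,\\
W(0,y,y')&=-\frac\lambda2\sum_{i,j}\partial_{ij}\phi^0(x)\,w_{ij}(y-y').
\end{align*}
This problem has constant coefficients, and its bounded solution is unique by the Fourier transform. It is the function of $y-y'$ with Fourier transform
\[
e^{-2v|k|^2(1+\lambda\bar\rho\hat w(k))}\;\frac\lambda2\sum_{i,j}\partial_{ij}\phi^0(x)\,\partial_{k_j}\big(k_i\hat w(k)\big).
\]
Assumption~(P) ensures that $1+\lambda\bar\rho\hat w\ge c$. Consequently,
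\begin{align*}
2\bar\rho\int_0^\infty\nabla_y\cdot\nabla_{y'}W(u,0,0)\dd u&=\frac12\sum_{i,j}\partial_{ij}\phi^0(x)\int\frac{\lambda\bar\rho\,\partial_{k_j}(k_i\hat w)}{1+\lambda\bar\rho\hat w}\frac{\mathrm dk}{(2\pi)^d}\\
&=\Pi(\bar\rho)\,\Delta\phi^0(x).
\end{align*}
In the last step we integrated $k_i\partial_{k_j}\log(1+\lambda\bar\rho\hat w)$ by parts. Dominated convergence in~\eqref{eq:rescaled} now shows that
\[
g^{-1}\E\la\eta_t,\varphi\ra\longrightarrow\int_0^t\!\!\int\Pi(\rho)\,\Delta P^0_{s,t}\varphi\dd x\dd s=\la\rho^{(1)}_t,\varphi\ra.
\]

\emph{Step 3: The correction does not vanish.} For $0<u\le\sup\rho$,
\[
\Pi'(u)=-\frac12\int\frac{\lambda^2u\,\hat w^2}{(1+\lambda u\hat w)^2}\frac{\mathrm dk}{(2\pi)^d}<0.
\]
The probability density $\rho_0$ is not constant, so $\Pi(\rho_0)$ is bounded and not constant. By Liouville's theorem, $\partial_t\rho^{(1)}|_{t=0}=\Delta\Pi(\rho_0)$ does not vanish identically. The last assertion follows from Theorem~\ref{thm:clt} and the identity $\sqrt N\,g=(N\ep^{2d})^{-1/2}$.
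\end{proof}

\begin{rem}
The number of correctors grows as $\theta$ decreases to $d$. Our proof therefore does not cover scalings in which $N\ep^d$ diverges more slowly than every power of $N$. Nor does it cover gradient forces between different species, for which the cancellation in~\eqref{eq:Q} fails. We do not claim that the rate in~\eqref{eq:rate} is optimal.
\end{rem}

\appendix

\section{Parabolic tools}\label{ap}

We prove Lemma~\ref{l:linear} by weighted energy estimates and duality, following the classical approach to heat kernel bounds~\cite{Dav}. In this appendix, $\|\cdot\|$ is the $L^2$ norm.

Call an operator \emph{admissible} if it is a fixed finite sum of finite products whose factors are $V$ or multiplications by $S\times S$ matrix functions. These functions are required to be bounded in $C_b^\infty([0,T]\times\R^d)$, uniformly in $\ep$. The \emph{symbol} of such an expression is obtained by replacing $V$ with $z\in I$. Admissible operators are uniformly bounded on $L^2$. The class is closed under products, adjoints, time derivatives and commutators with $\partial_j$. Since $V$ is self-adjoint, taking the adjoint transposes the symbol.

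\begin{lemma}[Symmetriser]\label{l:sym}
Let $\mathsf M$ be admissible, and suppose that the eigenvalues of its symbol have real parts bounded below by a positive constant. There is a self-adjoint admissible $\mathsf G$ such that $\mathsf G\ge c$ and $\mathsf G\mathsf M+\mathsf M^*\mathsf G\ge c$ for small $\ep$.
\end{lemma}

\begin{proof}
We first show that a self-adjoint admissible operator $\mathsf K$, whose symbol $K$ is symmetric with $K\ge c$, satisfies $\mathsf K\ge c-C\sqrt\ep$. Take $\chi\in C_c^\infty(\R^d)$ with $\|\chi\|=1$, and consider the isometry
\[
\mathcal U\psi(y,x):=\ep^{-d/4}\chi\big((x-y)/\sqrt\ep\big)\,\psi(x).
\]
In operator norm, $\mathcal UV=V_x\,\mathcal U+O(\sqrt\ep)$, and $\mathcal Uf=f(y)\,\mathcal U+O(\sqrt\ep)$ for bounded Lipschitz $f$. Hence $\mathsf K=\mathcal U^*\tilde{\mathsf K}\,\mathcal U+O(\sqrt\ep)$, where $\tilde{\mathsf K}$ is, for each $y$, the Fourier multiplier $K(t,y,\hat w(\ep k))$ in $x$. Plancherel's theorem gives the claim.

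Let $\mathsf m$ be the symbol of $\mathsf M$, and let $\Gamma:=\int_0^\infty e^{-u\mathsf m^\top}e^{-u\mathsf m}\dd u$. This matrix is symmetric, uniformly positive, and bounded with all its derivatives in $(t,x,z)$. It solves $\Gamma\mathsf m+\mathsf m^\top\Gamma=\mathrm{Id}$. Let $\tilde\Gamma=\sum_i\Gamma_i(t,x)z^i$ be its Bernstein polynomial on $I$. For a large fixed degree, $\tilde\Gamma$ and $\tilde\Gamma\mathsf m+\mathsf m^\top\tilde\Gamma$ are uniformly positive. We take for $\mathsf G$ the self-adjoint part of $\sum_i\Gamma_iV^i$ and apply the claim twice.
\end{proof}

\begin{lemma}[Weighted smoothing estimate]\label{l:energy}
Let $\mathcal P=\mathsf M\Delta+\sum_{|\nu|\le1}\mathsf K_\nu\partial^\nu$, with $\mathsf M$ as in Lemma~\ref{l:sym} and $\mathsf K_\nu$ admissible. Let $\ep\le r\le\sqrt{1+T}$, $q\in\R$ and $\omega:=\la(\cdot-y)/r\ra^q$. For small $\ep$, the equation $\partial_s\phi=\mathcal P\phi$ is well posed in $\cS$ and in the Sobolev spaces with weight $\omega$. If time is counted from the initial time, then for $s\le r^2$, $\ell\in[0,1]$ and $n\ge0$,
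\begin{equation}\label{eq:energy}
\sum_{j=0}^n(\ell^2+s)^j\|\omega\nabla^j\phi_s\|^2\le C_{n,q}\sum_{j=0}^n\ell^{2j}\|\omega\nabla^j\phi_0\|^2,
\end{equation}
with the convention $0^0=1$.
\end{lemma}

\begin{proof}
Replacing $r$ by $Rr$ in the definition of $\omega$, for a constant $R\ge1$, changes $\omega$ by a bounded factor. After this replacement we have $|\nabla\omega|\le C\omega/r$. Since $w$ is a Schwartz function and $r\ge\ep$, we also have $\|\omega V\omega^{-1}-V\|\le C_q/R$ in operator norm. Thus $\omega\mathsf K\omega^{-1}=\mathsf K+O(1/R)$ for each admissible $\mathsf K$.

Let $e_j:=\|\omega\nabla^j\phi\|$ and $E_j:=\sum_{|\nu|=j}\la\mathsf G\omega\partial^\nu\phi,\omega\partial^\nu\phi\ra$, so that $E_j$ is comparable to $e_j^2$. For $|\nu|=j$, the function $\psi:=\partial^\nu\phi$ solves $\partial_s\psi=\mathsf M\Delta\psi+f$ with $\|\omega f\|\le C\sum_{i\le j+1}e_i$. Integration by parts gives
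\[
\la\mathsf G\omega\psi,\omega\mathsf M\Delta\psi\ra=-\sum_i\la\mathsf G\omega\partial_i\psi,(\omega\mathsf M\omega^{-1})\,\omega\partial_i\psi\ra+O(r^{-1}e_je_{j+1}).
\]
For large $R$, Lemma~\ref{l:sym} and Young's inequality then yield
\[
\frac{\mathrm d}{\mathrm ds}E_j\le-c\,e_{j+1}^2+Cr^{-2}e_j^2+C\sum_{i<j}e_i^2.
\]
Set $E:=\sum_{j\le n}\sigma^j(\ell^2+s)^jE_j$. If $\sigma>0$ is small, the term arising from the derivative of $(\ell^2+s)^j$ is absorbed by the negative term of index $j-1$. So $E'\le Cr^{-2}E$, and~\eqref{eq:energy} follows from Gronwall's lemma.

The same computation, with a source term and with the same $\mathsf G$, applies uniformly to $(1-v)\Delta+v\mathcal P$ for $v\in[0,1]$. The method of continuity, starting from the heat equation, gives well-posedness in each weighted Sobolev space, and hence in $\cS$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
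By~\eqref{eq:A}, the operators $\cA$ and $\cA^*$ have the form $\mathcal P$. The symbols of their leading coefficients are $\mathsf D+O(\ep^2)$ and $\mathsf D^\top+O(\ep^2)$, with $\mathsf D$ as in~\eqref{eq:D}. The same holds for $\cA^0$ and its adjoint, with $\mathsf D(t,x,1)$ in place of $\mathsf D$. By Assumption~(P), Lemma~\ref{l:energy} applies to the forward equations and, after reversing time, to the backward ones.

(i) The uniform continuity on $\cS$ is~\eqref{eq:energy} with $r=\sqrt{1+T}$ and $\ell=1$. Since $(\cA-\cA^0)^*P^0_{s,t}\varphi=O(\ep^2)$ in $\cS$, Duhamel's formula gives the bound on $P-P^0$. For the last assertion, use Duhamel's formula and~\eqref{eq:energy} with $q=-d$. The constants do not depend on $y$, so Sobolev's inequality bounds every spatial derivative of the solution at every point $y$. Time derivatives are bounded by the equation.

(ii) Let $\phi_s:=P_{s,t}J_n(\cdot-y)$ and $\omega:=\la(\cdot-y)/r\ra^{d+1}$. By Sobolev's inequality on balls of radius $r$, it suffices to show that
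\begin{equation}\label{eq:goal}
r^j\|\omega\nabla^j\phi_s\|\le Cr^{-d/2},\qquad j\le2n-d-1.
\end{equation}
If $t-s\le\ep^2$, then $r$ is comparable to $\ep$, and~\eqref{eq:goal} follows from~\eqref{eq:energy} with $\ell=\ep$.

Otherwise $t-s$ is comparable to $r^2$. Let $s':=(s+t)/2$, and let $\psi$ solve $\partial_t\psi=\cA\psi$ on $[s',t]$ with $\psi_{s'}\in\cS$. Estimate~\eqref{eq:energy}, with weight $\omega^{-1}$ and $\ell=0$, and Sobolev's inequality give $\|\omega^{-1}\psi_t\|_{L^\infty}\le Cr^{-d/2}\|\omega^{-1}\psi_{s'}\|$. Since $\|\omega J_n(\cdot-y)\|_{L^1}\le C$, we deduce
\[
|\la\psi_{s'},\phi_{s'}\ra|=|\la\psi_t,J_n(\cdot-y)\ra|\le Cr^{-d/2}\|\omega^{-1}\psi_{s'}\|.
\]
Thus $\|\omega\phi_{s'}\|\le Cr^{-d/2}$. One more application of~\eqref{eq:energy}, on $[s,s']$ with $\ell=0$, proves~\eqref{eq:goal}.
\end{proof}

\end{document}
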